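# Selberg's exponent in the lattice point problem for products of hyperbolic planes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count the points of an orbit of an irreducible lattice $\Gamma\subset\mathrm{PSL}_2(\mathbb R)^d$ in a product of $d$ large hyperbolic discs, of total volume about $X$. For $d=1$, Selberg obtained the error term $O(X^{2/3})$. For $d\ge2$, the best exponent known to us is $(d+1)/(d+2)$, due to Bruggeman, Grunewald and Miatello; it tends to $1$ as $d$ grows. We prove the bound $O(X^{2/3+\varepsilon})$ for every $d$, all centres, and all congruence lattices, among them all Hilbert modular groups. The result is unconditional. In place of Selberg's eigenvalue conjecture we use a new density theorem for the exceptional spectrum, which holds at every point and for every irreducible lattice.

Section 1 describes the problem and states the results. Section 2 records the spectral expansion of the Poincaré series attached to point-pair invariants. Section 3, the arithmetic part of the argument, counts quaternions of norm one in small caps. The density theorem is deduced from this count in Section 4. In Section 5 we smooth the product of discs at a different scale in each factor and complete the proof.

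Throughout, $\varepsilon>0$ is arbitrarily small and may change from line to line. For families of positive numbers $X_j$, $Y_j$, $Z_j$, $K_j$, $U_j$, $\delta_j$, the same letter without an index denotes their product. The points $z,w$ range over a fixed compact set. Implied constants may depend on this set, on $\Gamma$, on $\varepsilon$, and on the data $\mathcal E$, $\theta$ of Theorem A.

## 1. Lattice points

Let $\mathbb H$ be the upper half plane, with the hyperbolic distance $\rho$ and the measure $dx\,dy/y^2$. Let $d\ge2$, and let $\Gamma$ be an irreducible lattice in $\mathrm{PSL}_2(\mathbb R)^d$. For $z,w\in\mathbb H^d$ and positive radii $\mathbf r=(r_1,\dots,r_d)$ we consider

$$
N(\mathbf r;z,w)=\#\{\gamma\in\Gamma:\ \rho(\gamma_jz_j,w_j)\le r_j,\ 1\le j\le d\}.\tag{1.1}
$$

We put

$$
X_j=e^{r_j},\qquad X_*=X/\min_jX_j .
$$

When all $r_j\ge1$, the product of the discs has volume $\asymp X$.

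For $d=1$ this is the hyperbolic circle problem, and Selberg's error term is $O(X^{2/3})$; see [8, Chapter 12]. For Hilbert modular groups and equal radii, the ergodic method of A. Gorodnik and A. Nevo [7] gives the exponent $(4d+1)/(4d+2)$, as computed in [3, Section 1]. R.W. Bruggeman, F. Grunewald and R.J. Miatello [3, Theorems 1.1 and 1.2] reduced this to $(d+1)/(d+2)$. They treated $z=w$, with the radii either all equal, or some fixed and the others equal. Their exponent stays the same if there are no exceptional eigenvalues at all.

Let us explain where the dependence on $d$ comes from. Smoothing every disc at the scale $\eta$ changes the volume by $\eta X$. The smoothed function involves spectral parameters up to $1/\eta$ in all $d$ variables, and the tempered spectrum contributes $X^{1/2}\eta^{-d/2}$. The two terms balance at $X^{(d+1)/(d+2)}$. However, the set on which several coordinates are close to the boundary has a relative volume equal to the *product* of the widths. We shall therefore use many choices of widths $\eta_j$ together, subject to $\eta_1\cdots\eta_d\gg X^{-1/3}$.

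A second obstacle has no counterpart for $d=1$. An eigenfunction may be exceptional in some variables and have large eigenvalues in the others. There may be infinitely many such functions, so they cannot all be moved into the main term. Bounding them individually would again spoil the exponent $2/3$.

We now introduce the spectral data. Let $\psi$ run over a real orthonormal basis of the discrete part of $L^2(\Gamma\backslash\mathbb H^d)$, consisting of joint eigenfunctions of the $d$ Laplacians:

$$
\Delta_j\psi=\left(\tfrac14-\nu_j^2\right)\psi,\qquad \nu_j=\nu_j(\psi)\in\mathcal S=i[0,\infty)\cup\left(0,\tfrac12\right].
$$

We call $\psi$ totally exceptional if $\operatorname{Re}\nu_j>0$ for every $j$. There are only finitely many such $\psi$, and the constant function is one of them [3, Section 1]. The Selberg transform of a disc of radius $r$ is

$$
h_r(\nu)=2\sqrt2\int_{-r}^r\sqrt{\cosh r-\cosh t}\;e^{\nu t}\,dt,\qquad h_r\!\left(\tfrac12\right)=4\pi\sinh^2\frac r2 .\tag{1.2}
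$$

**Theorem A.** *Let $\mathcal E$ be a finite set of basis elements containing all the totally exceptional ones. Let $0\le\theta\le\frac12$ be such that $\operatorname{Re}\nu_j(\psi)\le\theta$ for all $j$ and all $\psi\notin\mathcal E$. Then, uniformly for all positive radii,*

$$
N(\mathbf r;z,w)=\sum_{\psi\in\mathcal E}\psi(z)\psi(w)\prod_{j=1}^dh_{r_j}(\nu_j)+O\left(X^{2/3+\varepsilon}+X^{1/2+\varepsilon}X_*^{\theta}\right).\tag{1.3}
$$

**Corollary.** (i) *If $\Gamma$ is a congruence lattice, and in particular if $\Gamma$ is not cocompact, then*

$$
N(\mathbf r;z,w)=\frac{(4\pi)^d}{\operatorname{vol}(\Gamma\backslash\mathbb H^d)}\prod_{j=1}^d\sinh^2\frac{r_j}2+O\left(X^{2/3+\varepsilon}\right).\tag{1.4}
$$

(ii) *For every irreducible $\Gamma$ and every $\varepsilon$, there is a finite set $\mathcal E$ for which the error in (1.3), with equal radii, is $O(X^{5/6-1/(3d)+\varepsilon})$. For $d=2$ this is $O(X^{2/3+\varepsilon})$.*

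(iii) *Let $\mathfrak o$ be the ring of integers of a totally real field $F$ of degree $d$, and let $a_1,\dots,a_d$ be the conjugates of $a\in\mathfrak o$. Let $R(a)$ be the number of $(x,y)\in\mathfrak o^2$ with $x^2+y^2=a$. There is a constant $c_F>0$ such that, for all $U_j\ge1$,*

$$
\sum_{\substack{a\in\mathfrak o\\ 0\le a_j\le U_j}}R(a)R(a+1)=c_F\,U+O\left(U^{2/3+\varepsilon}\right).\tag{1.5}
$$

The exceptional spectrum is controlled by the following estimate, whose proof uses no spectral gap.

**Theorem B.** *For all $K_j\ge1$ and all $X_j\ge1$,*

$$
\sum_{\substack{\psi\\ |\nu_j|\le K_j,\ 1\le j\le d}}\psi(z)^2\prod_{j=1}^dX_j^{\operatorname{Re}\nu_j}\ll X^\varepsilon\left(K^2+\sqrt{XK}\right).\tag{1.6}
$$

*In particular, for $0\le\sigma\le\frac12$, the sum of $\psi(z)^2$ over those $\psi$ in this range with $\max_j\operatorname{Re}\nu_j\ge\sigma$ is $O(K^{2-3\sigma+\varepsilon})$.*

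Thus the weights in (1.6) cost essentially nothing as long as $X\le K^3$. This is exactly the relation between $X$ and $K$ that produces Selberg's exponent.

**Remark.** The radii in Theorem A are independent of each other and may be bounded. Taking differences, we therefore also cover the expanding strips of [3, Theorem 1.1]. For lattices with a small spectral gap and equal radii, [3, Theorem 1.2] keeps the totally exceptional terms and has the exponent $\frac23+\frac23t$, where $t=(1-1/d)\sup\operatorname{Re}\nu_j$ and the supremum is over non-constant $\psi$. Theorem A replaces this by $\max(\frac23,\frac12+t)$, which is smaller because $0<t<\frac12$. The sum (1.5) was studied for real quadratic fields by F. Chamizo and R.J. Miatello [5]; the exponent that [3] provides in that case is $3/4$.

## 2. Poincaré series

By a kernel we mean a real, bounded, measurable function $k$ of compact support on $[0,\infty)^d$. We regard it as a point-pair invariant,

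$$
k(z,w)=k\big(\rho(z_1,w_1),\dots,\rho(z_d,w_d)\big),
$$

and write $\int k$ for its integral over $w\in\mathbb H^d$. Convolution of point-pair invariants is denoted by $*$. The Selberg transform $\hat k(\nu)$, $\nu\in\mathcal S^d$, is the eigenvalue of the integral operator $k$ on joint eigenfunctions with parameter $\nu$. It is real, and it is multiplicative with respect to convolutions and to products of functions of separate variables [8, Chapter 1]. Since the spherical functions with parameter in $\mathcal S$ are bounded by $1$,

$$
|\hat k(\nu)|\le\int|k| .\tag{2.1}
$$

The Poincaré series

$$
\mathcal Pk(z,w)=\sum_{\gamma\in\Gamma}k(\gamma z,w)
$$

is, for fixed $z$, a bounded function of compact support on $\Gamma\backslash\mathbb H^d$. By unfolding, its inner product with $\psi$ is $\hat k(\nu)\psi(z)$. If $\Gamma$ has cusps, the same computation applies to the Eisenstein series that make up the continuous spectrum. All their parameters $\nu_j$ are purely imaginary; see [3, Section 4.2].

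The inner product of $\mathcal Pk(z,\cdot)$ and $\mathcal Pk'(w,\cdot)$ unfolds to $\mathcal P(k*k')(z,w)$. Hence Parseval's identity gives the absolutely convergent expansion

$$
\mathcal P(k*k')(z,w)=\int_{\mathcal S^d}\hat k(\nu)\hat k'(\nu)\,d\mu_{z,w}(\nu).\tag{2.2}
$$

Here $\mu_{z,w}$ consists of a mass $\psi(z)\psi(w)$ at each $\nu(\psi)$, together with the corresponding products of Eisenstein series against the Plancherel measure. The measure $\mu_z=\mu_{z,z}$ is positive. A prime on $\mu$ will indicate that the masses belonging to $\psi\in\mathcal E$ have been removed. The inequality $2|ab|\le|a|^2+|b|^2$ gives

$$
2\,|\mu'_{z,w}|\le\mu'_z+\mu'_w .\tag{2.3}
$$

All our kernels are built from discs. In one variable, let $\chi_r$ be the characteristic function of $[0,r]$, with $\chi_r=0$ for $r\le0$. Then $\hat\chi_r=h_r$ for $r>0$. For $0<\eta\le1$ put $\phi_\eta=\chi_\eta/h_\eta(\frac12)$, so that $\int\phi_\eta=1$.

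**Lemma 1.** *For $\nu\in\mathcal S$, $r>0$ and $0<\eta\le1$ we have*

$$
h_r(\nu)\ll(1+r)\,e^{r(1/2+\operatorname{Re}\nu)}(1+|\nu|)^{-3/2},\qquad \hat\phi_\eta(\nu)\ll(1+\eta|\nu|)^{-3/2}.\tag{2.4}
$$

*In the other direction,*

$$
h_r(\nu)\gg e^{r(1/2+\nu)}\quad\left(r\ge1,\ 0\le\nu\le\tfrac12\right),\qquad \hat\phi_\eta(\nu)\gg1\quad(\eta|\nu|\le1).\tag{2.5}
$$

*Moreover, $(\chi_r*\chi_r)(\rho)$ vanishes for $\rho>2r$, and*

$$
(\chi_r*\chi_r)(\rho)\ll e^{r-\rho/2}.\tag{2.6}
$$

*Proof.* The function $f(t)=\sqrt{\cosh r-\cosh t}$ is concave and decreasing on $[0,r]$, and $f(r-s)\le\sqrt{s\sinh r}$. We claim that

$$
h_r(i\kappa)\ll\kappa^{-3/2}\sqrt{\sinh r},\qquad\kappa>0.\tag{2.7}
$$

If $\kappa r\le1$, this follows from $h_r(i\kappa)\ll rf(0)$. Otherwise, partial integration shows that $\kappa h_r(i\kappa)$ is a constant multiple of $\int_0^rf'(t)\sin\kappa t\,dt$. The range $t\ge r-1/\kappa$ contributes at most $f(r-1/\kappa)$ to this integral. By the second mean value theorem, the remaining range contributes $O(|f'(r-1/\kappa)|/\kappa)$, which is $O(f(r-1/\kappa))$ by concavity. This proves (2.7).

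Both bounds in (2.4) follow from (2.7), together with the trivial estimate of (1.2) for $|\nu|\le1$ and the inequality $|\hat\phi_\eta|\le1$. For the first bound in (2.5), restrict (1.2) to $r-1\le t\le r-\frac12$. For the second, note that $\cosh\nu t\ge\cos1$ and $\cosh\frac t2\le\cosh\frac12$ when $|t|\le\eta$.

Finally, take two centres at distance $\rho$. Suppose a point has distances $a,b\le r$ from them and distance $s$ from their midpoint. The formula for the median gives

$$
2\cosh s\,\cosh\frac\rho2=\cosh a+\cosh b\le2\cosh r .
$$

Hence the intersection of the two discs has area at most $2\pi\cosh r/\cosh\frac\rho2$, which gives (2.6). ∎

**Remark.** The material of this section is standard. For bounds of the type (2.4), see also Chamizo [4].

## 3. Caps

By Margulis' arithmeticity theorem [13, Chapter IX], $\Gamma$ comes from a quaternion algebra; see [3, Section 2] and [11]. More precisely, there are a totally real field $F$ of degree $n\ge d$, with ring of integers $\mathfrak o$, and a quaternion algebra $B$ over $F$ with the following properties. The completion $B_j$ at the $j$-th real place is $\mathrm M_2(\mathbb R)$ for $j\le d$, and is Hamilton's algebra for $j>d$. With suitable identifications, $\Gamma$ is commensurable with the image $\Lambda$ of the group $\mathcal O^1$ of elements of norm one in an $\mathfrak o$-order $\mathcal O\subset B$. The case $B=\mathrm M_2(F)$ is included.

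We write $x_j$ for the image of $x\in B$ in $B_j$. On each $B_j$ we fix a Euclidean norm with $|\operatorname{nr}x_j|\le\|x_j\|^2$, where $\operatorname{nr}$ is the reduced norm, and we put $\|x\|=\max_j\|x_j\|$. The bilinear form

$$
\langle x,y\rangle=\operatorname{tr}(x\bar y)=\operatorname{nr}(x+y)-\operatorname{nr}x-\operatorname{nr}y
$$

is non-degenerate and maps $\mathcal O\times\mathcal O$ into $\mathfrak o$. A two-dimensional $F$-subspace of $B$ on which it remains non-degenerate will be called a regular plane.

We shall use repeatedly the bound

$$
\#\{t\in\mathfrak o:\ |t_j|\le T_j,\ 1\le j\le n\}\ll1+T_1\cdots T_n\tag{3.1}
$$

(cf. [11, Lemma 4.1]). Indeed, the box can be cut into $O(1+T_1\cdots T_n)$ boxes of volume less than $1$. None of these contains two integers, since their difference would have norm less than $1$ in absolute value.

**Lemma 2.** *Let $E$ be a regular plane, $a\in F^\times$, and $H\ge2$. The number of $x\in E\cap\mathcal O$ with $\operatorname{nr}x=a$ and $\|x\|\le H$ is $O(H^\varepsilon)$, uniformly in $E$ and $a$.*

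*Proof.* Suppose there is a solution $x_0$. Then $a\in\mathfrak o$ and $|N_{F/\mathbb Q}\,a|\le H^{2n}$. The plane $L=E\bar x_0$ contains $F$, so it is a commutative subalgebra of $B$, stable under conjugation. It is regular, and hence is either a quadratic extension of $F$ or $F\times F$.

Each solution $x$ is determined by $\xi=x\bar x_0$, which is an integer of $L$ with $\xi\bar\xi=a^2$. The ideal generated by $\xi$ in the maximal order of $L$ divides the rational integer $A=(N_{F/\mathbb Q}\,a)^2$. It can be chosen in at most $\tau(A)^{2n}\ll H^\varepsilon$ ways, where $\tau$ is the divisor function.

The $2n$ complex conjugates of $\xi$ are $O(H^2)$, and their product is a non-zero rational integer. So the logarithms of their absolute values are $O(\log H)$. We sort the $\xi$ into $O((\log H)^{2n})$ classes according to the integral parts of these logarithms. Two generators of the same ideal in the same class differ by a unit whose conjugates are all at most $e$ in absolute value. Such units satisfy one of finitely many monic integral equations of degree $2n$, so their number is bounded in terms of $n$. ∎

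When $B$ is a division algebra, every plane is regular. The next lemma allows us to treat $\mathrm M_2(F)$ at the same time.

**Lemma 3.** *Let $y_1,\dots,y_4$ be an $F$-basis of $B$. Either one of the pairs $(y_1,y_2)$, $(y_1,y_3)$, $(y_1,y_2+y_3)$ spans a regular plane, or both $(y_1,y_4)$ and $(y_2,y_3)$ do.*

*Proof.* Put $G(x,y)=\langle x,x\rangle\langle y,y\rangle-\langle x,y\rangle^2$. If the first alternative fails, the quadratic form $G(y_1,\cdot)$ vanishes identically on $W=Fy_2+Fy_3$. If $\langle y_1,y_1\rangle\ne0$, the projection of $W$ to $y_1^\perp$ would be a totally isotropic plane in a non-degenerate ternary space, which is impossible. Thus $\langle y_1,y_1\rangle=0$, and consequently $y_1$ is orthogonal to $W$. The Gram determinant of the basis is then

$$
-\langle y_1,y_4\rangle^2G(y_2,y_3)=G(y_1,y_4)\,G(y_2,y_3),
$$

and it is not zero. ∎

We call parameters $Y_j\ge1$ and $0<\delta_j\le1$ admissible if, for each $j$, at least one of $Y_j$ and $\delta_j$ equals $1$.

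**Lemma 4.** *Let $c\ge1$ be fixed, and let $Y_j,\delta_j$ $(1\le j\le n)$ be admissible, with $Y\delta\ge1$. Let $\mathcal C\subset\mathcal O^1$ satisfy*

$$
\|\gamma_j\|\le cY_j,\qquad\|\gamma_j-\alpha_j\|\le cY_j\delta_j\qquad(\alpha,\gamma\in\mathcal C,\ 1\le j\le n).
$$

*Then*

$$
\#\mathcal C\ll Y^\varepsilon\left(Y\delta+Y^2\delta^{5/2}\right).\tag{3.2}
$$

*Proof.* Fix $\alpha\in\mathcal C$. For $\gamma\in\mathcal C$, the difference $x=\gamma-\alpha$ satisfies $\langle x,\alpha\rangle=-\operatorname{nr}x$. Hence $x_j$ lies in the symmetric convex body

$$
C_j=\begin{cases}\{v\in B_j:\ \|v\|\le cY_j\},&\delta_j=1,\\[2pt] \{v\in B_j:\ \|v\|\le c\delta_j,\ |\langle v,\alpha_j\rangle|\le c^2\delta_j^2\},&\delta_j<1.\end{cases}
$$

In the second case $1\le\|\alpha_j\|\le c$, so $C_j$ is comparable with a box of sides $\delta_j,\delta_j,\delta_j,\delta_j^2$. We introduce the dual norm on $B\otimes_{\mathbb Q}\mathbb R$:

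$$
|y|=\max_j\ \sup_{v\in C_j}|\langle v,y_j\rangle| .
$$

Its unit ball has volume $\asymp Y^{-4}\delta^{-5}$, and

$$
\max_jY_j\delta_j^2\|y_j\|\ll|y|\ll\max_jY_j\delta_j\|y_j\| .\tag{3.3}
$$

By (3.1), for each $y\in\mathcal O$,

$$
\#\{\langle\gamma,y\rangle:\ \gamma\in\mathcal C\}\ll1+|y|^n .\tag{3.4}
$$

Let $\ell_1\le\dots\le\ell_{4n}$ be the successive minima of the $\mathbb Z$-lattice $\mathcal O$ for this norm. Minkowski's second theorem gives $\ell_1\cdots\ell_{4n}\ll Y^4\delta^5$. His first theorem gives a non-zero $t\in\mathfrak o$ with $|t_j|\ll(Y\delta)^{1/n}/(Y_j\delta_j)$. Multiplying a fixed $\mathbb Z$-basis of $\mathcal O$ by $t$ and using (3.3), we get $\ell_{4n}\ll(Y\delta)^{1/n}$.

An $F$-space of dimension $i-1$ has dimension $(i-1)n$ over $\mathbb Q$. We can therefore choose successively an $F$-basis $y_1,\dots,y_4\in\mathcal O$ with $|y_i|^n\le\lambda_i$, where $\lambda_i=\ell_{(i-1)n+1}^{\,n}$. These numbers satisfy

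$$
\lambda_1\le\lambda_2\le\lambda_3\le\lambda_4\ll Y\delta,\qquad\lambda_1\lambda_2\lambda_3\lambda_4\ll Y^4\delta^5 .
$$

Both $\lambda_1\lambda_3$ and $\min(\lambda_1\lambda_4,\lambda_2\lambda_3)$ are at most $\sqrt{\lambda_1\lambda_2\lambda_3\lambda_4}$. Thus, in either case of Lemma 3, we obtain $y,y'\in\mathcal O$ spanning a regular plane $E$, with

$$
|y|^n,\ |y'|^n\ll Y\delta,\qquad|y|^n|y'|^n\ll Y^2\delta^{5/2}.\tag{3.5}
$$

Write $\gamma=\gamma'+\gamma''$ with $\gamma'\in E$ and $\gamma''\in E^\perp$. The plane $E^\perp$ is also regular, and

$$
\operatorname{nr}\gamma'+\operatorname{nr}\gamma''=1 .
$$

The component $\gamma'$ is determined by $\langle\gamma,y\rangle$ and $\langle\gamma,y'\rangle$. By (3.4) and (3.5), it takes $O(Y\delta+Y^2\delta^{5/2})$ values.

Put $D=G(y,y')$, a non-zero element of $\mathfrak o$. By Cramer's rule, $D\gamma'\in\mathfrak oy+\mathfrak oy'$, so both $D\gamma'$ and $D\gamma''$ lie in $\mathcal O$. From (3.3), (3.5) and $\delta\ge1/Y$ we have $\|y\|,\|y'\|\ll Y^3$. Hence $\|D\gamma'\|,\|D\gamma''\|\ll Y^{13}$.

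Suppose first that $\operatorname{nr}\gamma''\ne0$. Once $\gamma'$ is given, so is the norm of $D\gamma''$. Lemma 2, applied in $E^\perp$, leaves $O(Y^\varepsilon)$ choices for $\gamma''$. The number of these $\gamma$ is within the bound (3.2).

Suppose next that $\operatorname{nr}\gamma''=0$. Then $\operatorname{nr}(D\gamma')=D^2$, and Lemma 2, applied in $E$, leaves only $O(Y^\varepsilon)$ choices for $\gamma'$. Also, $\gamma''$ is zero or lies on one of at most two isotropic lines of $E^\perp$. So these $\gamma$ lie on $O(Y^\varepsilon)$ affine $F$-lines. Let $e_1,\dots,e_4\in\mathcal O$ be a fixed $F$-basis. On each line, one of the functions $\langle\cdot,e_i\rangle$ is injective. Since $\langle\gamma-\alpha,e_i\rangle_j\ll Y_j\delta_j$, this function takes $O(Y\delta)$ values on $\mathcal C$, by (3.1). This case contributes $O(Y^{1+\varepsilon}\delta)$, and (3.2) follows. ∎

**Lemma 5.** *Let $c\ge1$ be fixed, and let $Y_j,\delta_j$ $(1\le j\le d)$ be admissible. Then*

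$$
\#\left\{\gamma\in\Gamma:\ \sinh\tfrac12\rho(\gamma_jz_j,w_j)\le cY_j\delta_j,\ 1\le j\le d\right\}\ll Y^\varepsilon\left(Y+Y^2\delta^{3/2}\right).\tag{3.6}
$$

*Proof.* The group $\Gamma$ is a finite union of cosets $(\Gamma\cap\Lambda)\gamma_0$. Replacing $z$ by $\gamma_0z$, we may count elements of $\mathcal O^1$ instead. If $Y\delta<1$, we increase the $\delta_j$ until $Y\delta=1$; the right side of (3.6) at most doubles. So we may assume $Y\delta\ge1$. For $j>d$ we put $Y_j=\delta_j=1$, noting that $\gamma_j$ is bounded at those places.

For $j\le d$ write $z_j=p_ji$ and $w_j=q_ji$, with bounded $p_j,q_j\in\mathrm{SL}_2(\mathbb R)$. The singular values of $q_j^{-1}\gamma_jp_j$ are $e^{\pm\rho/2}$, where $\rho=\rho(\gamma_jz_j,w_j)$. Hence this matrix is within $O(\sinh\frac\rho2)$ of $\mathrm{SO}(2)$. It follows that $\gamma_j$ is within $O(Y_j\delta_j)$ of the curve $q_j\mathrm{SO}(2)p_j^{-1}$, which is bounded and has bounded length.

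Cut this curve into $O(1/\delta_j)$ arcs of length at most $\delta_j$, for each $j\le d$. The elements to be counted then fall into $O(1/\delta)$ sets, each satisfying the hypothesis of Lemma 4 with a larger constant. Multiplying (3.2) by $1/\delta$ gives (3.6). ∎

**Remark.** Counts of elements that almost fix a point go back to H. Iwaniec and P. Sarnak [9]; over number fields, see V. Blomer and P. Michel [1]. Slicing a cap along short integral linear forms is a familiar device, used for spheres by J. Bourgain and Z. Rudnick [2]. The gain in Lemma 5 comes from cutting the curve into arcs *before* slicing. Each piece then has a side of length $\delta_j^2$, and this produces the exponent $3/2$ in (3.6).

## 4. Density

We prove Theorem B in a form that includes the continuous spectrum:

$$
\int_{|\nu_j|\le K_j}\ \prod_{j=1}^dX_j^{\operatorname{Re}\nu_j}\,d\mu_z(\nu)\ll X^\varepsilon\left(K^2+\sqrt{XK}\right).\tag{4.1}
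$$

Fix $J\subset\{1,\dots,d\}$. Let $I_J$ be the part of this integral in which $\operatorname{Re}\nu_j>0$ exactly for $j\in J$. Put

$$
Y_j=\sqrt{X_j}\quad(j\in J),\qquad Y=\prod_{j\in J}Y_j,\qquad K_0=\prod_{j\notin J}K_j .
$$

Let $k$ be the product of the functions

$$
k_j=\chi_{1+\log Y_j}\quad(j\in J),\qquad k_j=\phi_{1/K_j}\quad(j\notin J).
$$

By (2.5), we have $\hat k(\nu)^2\gg Y\prod_jX_j^{\operatorname{Re}\nu_j}$ on the domain of $I_J$. Since $\hat k^2\ge0$ on all of $\mathcal S^d$, the expansion (2.2) gives

$$
Y\,I_J\ll\mathcal P(k*k)(z,z).\tag{4.2}
$$

For $j\notin J$, the function $k_j*k_j$ is $O(K_j^2)$ and is supported in $\rho\le2/K_j$. For $j\in J$, we split the support of $k_j*k_j$ into the ranges $Z_j\le e^{\rho/2}<2Z_j$, where $Z_j\ll Y_j$ runs over powers of $2$. On such a range $k_j*k_j\ll Y_j/Z_j$, by (2.6).

We apply Lemma 5 with the parameters $(Z_j,1)$ for $j\in J$ and $(1,1/K_j)$ for $j\notin J$. This gives

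$$
\mathcal P(k*k)(z,z)\ll K_0^2\sum_{(Z_j)}\frac YZ\,Z^\varepsilon\left(Z+Z^2K_0^{-3/2}\right)\ll Y^{1+\varepsilon}\left(K_0^2+YK_0^{1/2}\right).
$$

Now $Y\le\sqrt X$ and $K_0\le K$. Dividing by $Y$ and summing over $J$, we obtain (4.1), and with it (1.6). For the last assertion of Theorem B, take one $X_j$ equal to $K^3$ and the others equal to $1$, and sum over $j$. Theorem B is proved.

We next bring in the spectral gap, in order to cover the range $X>K^3$.

**Lemma 6.** *With $\mathcal E$ and $\theta$ as in Theorem A, we have, for all $K_j\ge1$,*

$$
\int_{|\nu_j|\le K_j}\ \prod_{j=1}^dX_j^{\operatorname{Re}\nu_j}\,d|\mu'_{z,w}|(\nu)\ll X^\varepsilon\left(K^2+X_*^\theta K^{2-3\theta}\right).\tag{4.3}
$$

*Proof.* By (2.3), it suffices to treat $\mu'_z$. This measure is concentrated on those $\nu$ with $\operatorname{Re}\nu_j\le\theta$ for all $j$ and $\operatorname{Re}\nu_i=0$ for at least one $i$. Consider the part belonging to a given $i$. Choose $1\le X_j'\le X_j$, with $X_i'=1$, whose product is $\min(X/X_i,K^3)$. On this part,

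$$
\prod_jX_j^{\operatorname{Re}\nu_j}\le\max\left(1,X_*/K^3\right)^\theta\prod_j(X_j')^{\operatorname{Re}\nu_j}.
$$

By (4.1), the integral of the last product is $O(X^\varepsilon K^2)$. ∎

**Remark.** The passage from a lattice point bound to a density theorem by positivity is the method of P. Sarnak and X. Xue [14]. For compact quotients of $\mathbb H^d$, D. Kelmer and P. Sarnak [11] used a related argument with the trace formula, that is, after integration over $z$. Here we need the estimate at a prescribed point, and Lemma 5 supplies it.

## 5. Smoothing

Let $M$ be the least non-negative integer with $2^M\ge X^{1/3}$. For $\mathbf m=(m_1,\dots,m_d)$ with integers $m_j\ge0$, write $|\mathbf m|=m_1+\dots+m_d$. In the $j$-th variable put

$$
s_{j,m}=\chi_{r_j}*\phi_{2^{-m}},\qquad f_{j,0}=s_{j,0},\qquad f_{j,m}=s_{j,m}-s_{j,m-1}\quad(m\ge1).
$$

We also introduce the non-negative functions

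$$
b_{j,0}=\chi_{r_j+2}*\phi_1,\qquad b_{j,m}=\left(\chi_{r_j+3\cdot2^{-m}}-\chi_{r_j-3\cdot2^{-m}}\right)*\phi_{2^{-m}}\quad(m\ge1).
$$

The function $s_{j,m}$ takes values in $[0,1]$ and agrees with $\chi_{r_j}$ for $|\rho-r_j|>2^{-m}$. Further, $b_{j,0}=1$ for $\rho\le r_j+1$, and $b_{j,m}=1$ for $|\rho-r_j|\le2^{1-m}$ when $m\ge1$. Therefore, for all $m\ge0$,

$$
|f_{j,m}|\le b_{j,m},\qquad|\chi_{r_j}-s_{j,m}|\le b_{j,m},\qquad\chi_{r_j}\le b_{j,0},\qquad\int b_{j,m}\ll2^{-m}X_j .\tag{5.1}
$$

We define three kernels, in which the $j$-th factor is a function of the $j$-th variable:

$$
\chi=\prod_j\chi_{r_j},\qquad f=\sum_{|\mathbf m|\le M}\prod_jf_{j,m_j},\qquad b=d\sum_{|\mathbf m|=M}\prod_jb_{j,m_j}.\tag{5.2}
$$

Then $N(\mathbf r;z,w)=\mathcal P\chi(z,w)$. Each sum in (5.2) has $O(X^\varepsilon)$ terms.

**Lemma 7.** *We have $|\chi-f|\le b$ everywhere, and $\int b\ll X^{2/3+\varepsilon}$.*

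*Proof.* For $0\le i\le d$ let

$$
g_i=\sum_{m_1+\dots+m_i\le M}\ \prod_{j\le i}f_{j,m_j}\prod_{j>i}\chi_{r_j},
$$

so that $g_0=\chi$ and $g_d=f$. The sum over $m_i$ telescopes, and we find

$$
g_{i-1}-g_i=\sum_{m_1+\dots+m_i=M}\ \left(\chi_{r_i}-s_{i,m_i}\right)\prod_{j<i}f_{j,m_j}\prod_{j>i}\chi_{r_j}.
$$

By (5.1), this is at most $b/d$ in absolute value. Summing over $i$ proves the first assertion. Each product in $b$ has integral $O(2^{-M}X)$, which proves the second. ∎

For any kernel $k$, we denote the remainder by

$$
\mathcal Rk=\mathcal Pk(z,w)-\sum_{\psi\in\mathcal E}\psi(z)\psi(w)\,\hat k(\nu(\psi)).
$$

By (2.1), the finite sum here is $O(\int|k|)$.

**Lemma 8.** *Let $|\mathbf m|\le M$, and let $k$ be either $\prod_jf_{j,m_j}$ or $\prod_jb_{j,m_j}$. Then*

$$
\mathcal Rk\ll X^{2/3+\varepsilon}+X^{1/2+\varepsilon}X_*^\theta .\tag{5.3}
$$

*Proof.* The $j$-th factor of $k$ is a function $\chi_r*\phi_\eta$, or a difference of two such functions, with $r\le r_j+2$ and $2^{-m_j}\le\eta\le1$. Thus $k$ is a finite linear combination of convolutions, and (2.2) gives $\mathcal Rk=\int\hat k\,d\mu'_{z,w}$. By (2.4),

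$$
\hat k(\nu)\ll X^{1/2+\varepsilon}\prod_jX_j^{\operatorname{Re}\nu_j}(1+|\nu_j|)^{-3/2}(1+2^{-m_j}|\nu_j|)^{-3/2}.
$$

We divide the spectrum into the boxes $K_j/2\le1+|\nu_j|<K_j$, with $K_j=2,4,8,\dots$. Lemma 6 yields

$$
\mathcal Rk\ll X^{1/2+\varepsilon}\sum_{(K_j)}\left(K^{1/2}+X_*^\theta K^{1/2-3\theta}\right)\prod_j(1+2^{-m_j}K_j)^{-3/2}.
$$

The sums factor. For any $a\le\frac12$ we have

$$
\sum_{K_j}K_j^a\,(1+2^{-m_j}K_j)^{-3/2}\ll(1+m_j)\,2^{m_j\max(a,0)}.
$$

Since $|\mathbf m|\le M$, it follows that

$$
\mathcal Rk\ll X^{1/2+\varepsilon}\left(2^{M/2}+X_*^\theta+X_*^\theta\,2^{M(1/2-3\theta)}\right).
$$

We have $2^M\asymp X^{1/3}$ and $X_*\le X$, so the first and third terms in the parentheses are $O(X^{1/6})$. ∎

We can now prove Theorem A. By Lemma 7 and (2.1),

$$
|\mathcal R(\chi-f)|\le\mathcal Pb(z,w)+O\left(\textstyle\int b\right)\le|\mathcal Rb|+O\left(X^{2/3+\varepsilon}\right).
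$$

Hence $|\mathcal R\chi|\le|\mathcal Rf|+|\mathcal Rb|+O(X^{2/3+\varepsilon})$. Applying Lemma 8 to each term of $f$ and of $b$, we obtain (1.3).

It remains to deduce the Corollary.

In (i), a congruence lattice is one that contains the image of a principal congruence subgroup of $\mathcal O^1$. By J.-P. Serre's theorem [15], every non-cocompact $\Gamma$ is of this kind. For congruence lattices, the bound of H. Kim and F. Shahidi [12], with the Jacquet–Langlands correspondence [10], gives $\operatorname{Re}\nu_j\le\frac19$ for all $j$ and every non-constant $\psi$; see [3, Section 4.2]. We take $\theta=\frac19$ in Theorem A. By (2.4), the non-constant members of $\mathcal E$ contribute $O(X^{11/18+\varepsilon})$, and the last term of (1.3) obeys the same bound. Since $\frac{11}{18}<\frac23$, this proves (1.4).

In (ii) we may suppose that $\Gamma$ is cocompact. Kelmer and Sarnak [11, Theorem 2] proved that, for each $\varepsilon$, all but finitely many $\psi$ satisfy $\max_j\operatorname{Re}\nu_j\le\frac13+\varepsilon$. We put the remaining ones into $\mathcal E$, together with the totally exceptional ones, and use $X_*=X^{1-1/d}$.

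For (iii), let $\mathcal O\subset\mathrm M_2(F)$ be the order consisting of the matrices

$$
\gamma=\begin{pmatrix}x_1+x_3&x_4+x_2\\ x_4-x_2&x_1-x_3\end{pmatrix},\qquad x_1,\dots,x_4\in\mathfrak o .
$$

Its group $\mathcal O^1$ contains the principal congruence subgroup of level $2$, so $\Gamma=\mathcal O^1/\{\pm1\}$ is a congruence lattice. Put $a=x_3^2+x_4^2$. The condition $\det\gamma=1$ reads $x_1^2+x_2^2=a+1$. The sum of the squares of the entries is then $4a+2$, so that $\sinh^2\frac12\rho(\gamma_ji,i)=a_j$. Therefore the sum in (1.5) equals $2N(\mathbf r;z,z)$, with $z=(i,\dots,i)$ and $\sinh^2\frac12r_j=U_j$. Now (1.4) gives (1.5), with $c_F=2(4\pi)^d/\operatorname{vol}(\Gamma\backslash\mathbb H^d)$.

**Remark.** Summing products of successive differences over $|\mathbf m|\le M$, as in (5.2), is S.A. Smolyak's construction [16] from the theory of quadrature. The accompanying majorant $b$ makes it applicable to a counting problem. This smoothing removes the dependence on $d$, but does not suffice for (1.4): if Theorem B is replaced by the local Weyl bound and $\operatorname{Re}\nu_j\le\theta$, the best choice of $M$ leads only to the exponent $\frac23+\frac23\theta$ for general radii.

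**Concluding Remark.** For congruence lattices, (1.4) brings the problem in every degree to the point reached by Selberg for $d=1$, apart from the factor $X^\varepsilon$. We do not reach the exponent $1/2$ that one expects to be true. To our knowledge, $2/3$ has not been lowered for a general lattice and prescribed centres even when $d=1$. Much more is known in rank one for almost every centre, through the maximal estimates of D. Chatzakos and P. Dimakis [6]; see also M. Voskou [17]. Unlike [3], we have not followed the dependence on the centres as they approach a cusp. Finally, Serre's conjecture on the congruence subgroup property, discussed in [11], would extend (1.4) to every irreducible lattice with $d\ge2$.
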